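\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Lv}{{\mathcal L}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\diam}{{\rm diam}\,}
\newcommand{\ord}{{\rm ord}\,}
\newcommand{\sect}[2]{\vskip.3in\noindent{\bf\S #1.} {\sc #2}\par\nobreak}
\newcommand{\no}[2]{\bigbreak\noindent(#1) {\it #2}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Sharp Order of Subellipticity in Complex Neumann Problem}
\centerline{\bf and D'Angelo's Multiplicity Conjecture}

\bigbreak

This note has three aims. (i) To show that on every smoothly bounded pseudoconvex domain the best order of subellipticity for $(0,q)$-forms is the reciprocal of Catlin's order of contact of families of $q$-dimensional complex manifolds. (ii) To prove D'Angelo's conjecture that the subelliptic estimate for $(0,1)$-forms holds with order $\frac1{2\mu}$ at a boundary point of multiplicity $\mu$, and hence with order $2^{n-2}/m^{n-1}$ at a point of type $m$ in $\C^n$. (iii) To establish the tool behind both results: a conformal martingale in the zero-set of a real-analytic plurisubharmonic function moves inside a complex subvariety of that set.

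\medbreak For special domains in $\C^3$ the effective Kohn algorithm of [Siu2017] makes the constant function $1$ a multiplier of order $1/(3\mu^72^{\mu^2+3})$. Every differentiation in that algorithm halves the order. We work with bounded plurisubharmonic weights instead of multipliers. When a good weight does not exist, there is a random walk which stays close to the boundary for a long time. We look at this walk in an extremal holomorphic chart. By (iii) the chart could be improved unless it already lies close to the boundary, and in that case it contains a large complex disk.

\medbreak The results are stated in \S1. The theorem on martingales occupies \S2 and \S3. Weights and walks are compared in \S4, and the sharp order is determined in \S5. The last two sections treat the multiplicity.

\medbreak We write $\B^k$ for the unit ball of $\C^k$, with $\B=\B^n$ and $\Delta=\B^1$, and $B(a,t)$ for the ball of center $a$ and radius $t$. The complex structure is $J$, and $\Lv f(\xi,\xi')=\sum f_{j\bar k}\xi_j\overline{\xi'_k}$ is the complex Hessian. The polarization $f(z,\bar w)$ of a real-analytic function $f$ is obtained by replacing $\bar z$ by $\bar w$ in its power series. Expectation is denoted by $\E$. The positive constants $C,c$ may change from line to line and never depend on the small parameter $\delta$.

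\vskip.3in\noindent{\sc Table of Contents}

\medbreak\noindent\S 1. Background and Statement of Results

\medbreak\noindent\S 2. Subvarieties in Zero-Set of Plurisubharmonic Function

\medbreak\noindent\S 3. Conformal Martingales in Zero-Set

\medbreak\noindent\S 4. Weights and Random Walks

\medbreak\noindent\S 5. Extremal Charts and Sharp Order of Subellipticity

\medbreak\noindent\S 6. Multiplicity and Size of Disks

\medbreak\noindent\S 7. Subelliptic Estimate of Order Conjectured by D'Angelo

\sect{1}{Background and Statement of Results}

\no{1.1}{Subelliptic Estimates and Earlier Bounds.} Throughout, $\Omega=\{r<0\}$ is a bounded pseudoconvex domain in $\C^n$ with smooth defining function $r$, $P$ is a boundary point, and $1\leq q\leq n-1$. The subelliptic estimate of order $\varepsilon$ for $(0,q)$-forms holds at $P$ if, for some neighborhood $U$ of $P$,
$$
|||\varphi|||_\varepsilon^2\leq C\left(\|\bar\partial\varphi\|^2+\|\bar\partial^*\varphi\|^2+\|\varphi\|^2\right)
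$$
for all smooth $(0,q)$-forms $\varphi$ in the domain of $\bar\partial^*$ supported in $U\cap\bar\Omega$. The norm on the left is the tangential Sobolev norm of [Kohn1979]. Let $s_q$ be the supremum of these $\varepsilon\geq0$. The {\it type} $m$ at $P$ is the supremum of $\ord(r\circ\gamma)/\ord(\gamma-P)$ over nonconstant holomorphic curve germs $\gamma$ at $P$.

\medbreak Catlin proved $m^{-n^2m^{n^2}}\leq s_1\leq 1/m$ in [Catlin1983, Catlin1987]. For {\it special domains}, given near $P=0$ by $\re z_n+\sum|F_j(z_1,\cdots,z_{n-1})|^2<0$ with $F_j$ holomorphic, effective forms of Kohn's algorithm were developed in [Siu2010, Siu2017, Kim-Zaitsev2021]. They give orders which are exponentially small in a power of $m$. The case where $F_j$ also depends on $z_n$ is studied in [Siu2023]. For triangular systems $F_j$ the order conjectured by D'Angelo was obtained in [Catlin-Cho2008]; see also [Khanh-Zampieri2008]. For a class of dilation-invariant special domains with $n\leq5$, the number $s_1$ was identified with the reciprocal of Catlin's order of contact in [Dall'Ara-Mongodi2023], where the general problem is also surveyed.

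\no{1.2}{Catlin's Two Criteria.} Put $\Sigma_\delta=\{|r|<\delta\}$. A {\it $q$-disk of radius $t$} is a holomorphic map $\gamma:t\B^q\to\C^n$ such that $d\gamma(0)$ is isometric and $\|d\gamma\|\leq2$. We use the following two theorems.

\medbreak\noindent(N) [Catlin1983] Suppose the estimate of order $\varepsilon$ for $(0,q)$-forms holds on $U$. If a compact subset of $U$ contains $q$-disks $\gamma_j$ of radii $t_j\to0$ with $|r\circ\gamma_j|\leq Ct_j^\eta$, then $\varepsilon\leq1/\eta$.

\medbreak\noindent(S) [Catlin1987, Theorem 2.2] Suppose that for every small $\delta$ there is a smooth plurisubharmonic function on $U\cap\bar\Omega$, bounded by $1$ in absolute value, such that the sum of any $q$ eigenvalues of its complex Hessian is $\geq c\delta^{-2\varepsilon}$ on $U\cap\Omega\cap\Sigma_\delta$. Then the estimate of order $\varepsilon$ for $(0,q)$-forms holds at $P$.

\medbreak Let $d_q(G)$ be the supremum of the radii of the $q$-disks in an open set $G$. The {\it order of contact} $\eta_q$ at $P$ is the infimum, possibly $\infty$, of all $\eta>0$ such that
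$$
d_q(\Sigma_\delta\cap U)=O(\delta^{1/\eta})\quad\hbox{as }\delta\to0
$$
for some neighborhood $U$ of $P$. Then (N) gives $s_q\leq1/\eta_q$. Our first result is that this is the only obstruction.

\no{1.3}{Theorem (Sharp Order of Subellipticity).} For every smoothly bounded pseudoconvex domain in $\C^n$, every boundary point, and every $1\leq q\leq n-1$,
$$
s_q=\frac1{\eta_q}.
$$

\no{1.4}{Multiplicity.} Take $P=0$. The {\it multiplicity} $\mu$ at $P$ is the supremum of $\dim_\C{\mathcal O}_{\C^n,0}/I$ over all ideals $I$ of finite codimension such that the Taylor series of $r$ lies in the ideal of $\C[[z,\bar z]]$ generated by $I$ and $\bar I$. For a special domain it is the codimension of $(z_n,F_1,F_2,\cdots)$, the multiplicity used in [Siu2017]. In general $2\mu$ is D'Angelo's invariant $B(\partial\Omega,P)$, as we recall in (6.1). He conjectured that $s_1\geq\frac1{2\mu}$ [D'Angelo1993, p.205].

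\no{1.5}{Theorem (D'Angelo's Conjecture).} (a) If the type $m$ at $P$ is finite, then the subelliptic estimate for $(0,1)$-forms holds at $P$ with order
$$
\varepsilon=\frac1{2\mu}\geq\frac{2^{n-2}}{m^{n-1}}.
$$
(b) Let $H$ be a complex $(n-q+1)$-plane through $P$ transversal to $\partial\Omega$. If $\Omega\cap H$ has finite type $m'$ and multiplicity $\mu'$ at $P$, then $s_q\geq\frac1{2\mu'}\geq 2^{n-q-1}/(m')^{n-q}$.

\no{1.6}{Remark on Optimality.} Both bounds in (1.5)(a) are attained by examples of the kind introduced by D'Angelo. For
$$
r=\re z_n+|z_1|^{2k}+\sum_{j=2}^{n-1}|z_j^k-z_nz_{j-1}|^2
$$
we have $m=2k$ and $\mu=k^{n-1}$ at $0$. For small real $t\neq0$, the smooth curve given by $z_n=it$ and $z_{j-1}=z_j^k/(it)$ for $2\leq j\leq n-1$ has contact $2k^{n-1}$ with the boundary. So $s_1\leq1/(2k^{n-1})$ by (N).

\medbreak Theorem (1.3) has to be a statement about a supremum, because $s_1$ need not be attained [Catlin-D'Angelo2010, Theorem 7.2]. We do not decide whether the bound $d_q(\Sigma_\delta\cap U)=O(\delta^\varepsilon)$ always gives the estimate of order exactly $\varepsilon$. Nor do we prove anything about the termination of Kohn's algorithm.

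\sect{2}{Subvarieties in Zero-Set of Plurisubharmonic Function}

\no{2.1}{Isotropic Sets and Leaves.} In this section and the next, $\rho$ is a real-analytic plurisubharmonic function on $\B$ whose polarization $\rho(z,\bar w)$ is defined for all $z,w\in\B$. Let $Z=\{\rho=0\}$. We allow $\rho\equiv0$. For $Q\subset\B$ the set
$$
Q^\perp=\{z\in\B:\rho(z,\bar w)=0\hbox{ for all }w\in Q\}
$$
is a complex subvariety of $\B$. Call $Q$ {\it isotropic} if $Q\subset Q^\perp$. In that case $Q^{\perp\perp}$ is an isotropic subvariety containing $Q$, as in [Diederich-Fornaess1978]. By the identity theorem, every holomorphic image in $Z$ of a connected complex manifold is isotropic, and the complexification of an isotropic real-analytic arc lies in $Z$.

\medbreak Write $z\sim w$ if $z$ and $w$ are joined by a finite chain of holomorphic disks in $Z$. The equivalence classes are the {\it leaves}. A connected isotropic set $Q$ lies in one leaf, since it lies in a connected component of $Q^{\perp\perp}$. By Montel's theorem the relation $\sim$ is a countable union of compact sets.

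\no{2.2}{Lemma.} Let $f(x,\zeta)$ be a real-analytic plurisubharmonic germ at the origin of $\C^k\times\C^l$ which vanishes whenever $\zeta=0$ and whenever $x$ is real. Then $f\equiv0$.

\medbreak\noindent{\it Proof.} By restricting $x$ to complexified real lines and $\zeta$ to lines through $0$, we may assume $k=l=1$. Put $y={\rm Im}\,x$. If $f\not\equiv0$, write $f=a(\re x,\zeta)y^\nu+O(y^{\nu+1})$ with $\nu\geq1$ and $a\not\equiv0$. Fix $\re x$ so that $a=a(\zeta)\not\equiv0$. We have $a(0)=0$. The coefficient of $y^{2\nu-2}$ in the determinant of $\Lv f$ gives
$$
(\nu-1)\,a\,a_{\zeta\bar\zeta}\geq\nu|a_\zeta|^2.
$$
For $\nu=1$ this forces $a\equiv0$. For $\nu\geq2$ we have $a\geq0$ because $f_{x\bar x}\geq0$. The inequality then says that $-a^{-1/(\nu-1)}$, with value $-\infty$ at the zeros of $a$, is subharmonic. It is not identically $-\infty$ and is $\leq-c|\zeta|^{-1/(\nu-1)}$. This is impossible, since its maximum on $|\zeta|=t$ is convex in $\log t$. Q.E.D.

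\no{2.3}{Proposition.} Every leaf is covered by countably many isotropic subvarieties of $\B$.

\medbreak\noindent{\it Proof.} A subvariety is a countable union of complex submanifolds. By induction on the length of a chain, it therefore suffices to fix a complex submanifold $W\subset Z$ and to cover all disks $\gamma:\Delta\to Z$ with $\gamma(0)\in W$.

\medbreak For an integer $N$, a ball $G\subset\B$ from a countable basis, and a tuple $w=(w_1,\cdots,w_N)$ of points of $\B$, put $V_w=G\cap\{w_1,\cdots,w_N\}^\perp$. Let ${\mathcal T}$ be the set of pairs $(p,w)$ with $p\in W\cap V_w$ and $V_w\subset Z$. Say that $\gamma$ {\it belongs to} $(p,w)\in{\mathcal T}$ if $\gamma(0)=p$ and the germ of $\gamma$ lies in $V_w$. An intersection of subvarieties is locally a finite intersection. Applying this to $\gamma(\Delta)^{\perp\perp}$, we see that each of our disks belongs to some pair, for some $N$ and $G$. Fix $N$ and $G$.

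\medbreak Let $R$ be a real-analytic submanifold, of dimension $k$, of the manifold of all pairs $(p,w)$ with $p\in W\cap G$. We show by induction on $k$ that the disks belonging to points of ${\mathcal T}\cap R$ are covered by countably many isotropic subvarieties. For $k=0$ use the irreducible components of $V_w$, which are isotropic.

\medbreak For $k>0$, call a subset of $R$ {\it thin} if it is covered by countably many real-analytic submanifolds of smaller dimension. By induction thin sets may be discarded. In particular we discard the points of ${\mathcal T}\cap R$ near which ${\mathcal T}\cap R$ is thin. We may assume that $R$ is parametrized by the real points $x$ of a polydisk $\Pi\subset\C^k$, and that $p(x)$ and the conjugates $\bar w_i(x)$ extend to holomorphic maps of $\Pi$ into $W\cap G$ and $\B$. Let
$$
{\mathcal V}=\{(x,z)\in\Pi\times G:\rho(z,\bar w_i(x))=0\hbox{ for all }i\},
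$$
and let $\Gamma$ be the graph of $p$. For each irreducible component of ${\mathcal V}$ take a resolution of singularities $\pi:{\mathcal M}\to{\mathcal V}$, with ${\mathcal M}$ connected. Decompose $\pi^{-1}(\Gamma)$ into countably many complex submanifolds on which $x\circ\pi$ has constant rank. The images of those of rank $<k$ meet $\R^k$ in a thin set, which we discard.

\medbreak Suppose $\gamma$ belongs to a remaining point $x_0$. The germ of $(x_0,\gamma)$ lies in one component $\pi({\mathcal M})$. A point of ${\mathcal M}$ over $(x_0,p(x_0))$ lies on a piece of rank $k$. Near it, ${\mathcal M}$ therefore has coordinates $(x,\zeta)$ with $\{\zeta=0\}\subset\pi^{-1}(\Gamma)$. The pullback of $\rho(z)$ vanishes for $\zeta=0$, because $W\subset Z$. It also vanishes for $x\in{\mathcal T}$, and hence for all real $x$ near $x_0$. By (2.2) it vanishes on ${\mathcal M}$. So the image $Q$ of ${\mathcal M}$ in $G$ is isotropic, and $\gamma(\Delta)\subset Q^{\perp\perp}$. There are only countably many ${\mathcal M}$. Q.E.D.

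\bigbreak Let $S\subset Z$ be a real-analytic submanifold. Call $u\in T_xS$ a {\it null vector} if either $Ju\in T_xS$ and $\Lv\rho(u,u)=0$, or $u$ is tangent to an isotropic real-analytic arc in $S$. In both cases $u$ lies in the kernel of $\Lv\rho$, and $d\rho(Ju)=0$. The next proposition is a version with parameters of the main argument of [Diederich-Fornaess1978], extended to null vectors of the second kind.

\no{2.4}{Proposition.} Let ${\mathcal B}$ be a nonempty subset of $Z$. There are an open set $U$ meeting ${\mathcal B}$, closed real-analytic submanifolds $S,\tilde S$ of $U$ with ${\mathcal B}\cap U\subset S\subset\tilde S\subset Z$, and a smooth map $\hat c:U\to\R^l$, such that

\smallbreak\noindent(i) the nonempty fibers $W_c=\tilde S\cap\{\hat c=c\}$ are connected complex submanifolds, and

\smallbreak\noindent(ii) every null vector of $S$ is tangent to the fiber through its base point.

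\medbreak\noindent{\it Proof.} Among all open sets $U$ meeting ${\mathcal B}$ and all connected real-analytic submanifolds $S\subset U$ containing ${\mathcal B}\cap U$, choose a pair with $\dim S$ minimal. A real-analytic function $f$ on $S$ which vanishes on ${\mathcal B}\cap U$ is identically zero. Otherwise, in local coordinates, some derivative of $f$ would vanish on ${\mathcal B}$ and have nonzero differential at a point of ${\mathcal B}$, contrary to minimality. Thus $S\subset Z$. For the same reason we can always avoid a proper analytic subset of $S$ by moving to a neighborhood of another point of ${\mathcal B}$. We do so without further mention.

\medbreak Choose a real-analytic submersion $c:S\to\R^l$ whose differential kills all null vectors, with $l\geq0$ as large as possible after such moves. Let $S_c$ be its fibers. Parametrize $S$ by $(c,x)$ and extend the parametrization holomorphically in $x$. We may assume that its complex rank in $x$ is a constant $k$. The rank theorem gives a real-analytic family of holomorphic embeddings $\zeta\mapsto\iota(c,\zeta)$ of a ball in $\C^k$, whose images $W_c$ contain $S_c$ and satisfy $TW_c=TS_c+JTS_c$ along $S_c$. We claim that $W_c\subset Z$.

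\medbreak Regard $S$ as a submanifold, and $\rho$ as a function, of $(c,\zeta)$-space. Let $I$ be the ideal of $S$ there. If the claim fails, then $\rho\in I^\nu\setminus I^{\nu+1}$ for some $\nu\geq1$. On each slice $c={\rm const}$ put $\alpha(u)=-d\rho(Ju)$ and $\omega=d\alpha$, so that $\omega(u,Ju)=4\Lv\rho(u,u)\geq0$. We construct an involutive proper subbundle ${\mathcal N}$ of $\ker dc\subset TS$ which contains all null vectors. By the Frobenius theorem this contradicts the maximality of $l$.

\medbreak If $\nu=1$, then $\alpha|_{S_c}\neq0$, because $TS_c+JTS_c=\C^k$. Let ${\mathcal N}$ consist of the $u\in TS_c$ with $\alpha(u)=0$ and $\omega(u,TS_c)=0$. We may assume its rank is constant. It contains the null vectors, and it is involutive by Cartan's formula.

\medbreak If $\nu\geq2$, let $a_x$ be the term of degree $\nu$ in the Taylor series of $\rho(c,\cdot)$ at $x\in S_c$. We may assume $a_x\neq0$. It is plurisubharmonic and invariant under translation by $T_xS_c$. Since $T_xS_c+JT_xS_c=\C^k$, it is convex. In particular $\nu$ is even. Put
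$$
{\mathcal N}_x=\{u\in T_xS_c:\partial_{Ju}a_x\equiv0\}.
$$
This is a proper subspace, and we may assume its dimension is constant. If $u$ is a null vector of the first kind, so is $Ju$; hence $Ju\in T_xS_c$ and $u\in{\mathcal N}_x$. If $u$ is tangent to an isotropic arc, then the arc lies in $S_c$ and its complexification lies in $W_c\cap Z$. So $a_x$ vanishes on the line $\R Ju$, and $u\in{\mathcal N}_x$ by convexity.

\medbreak To prove involutivity, extend real-analytic sections of $\ker dc$ to vector fields tangent to the slices. These fields preserve the powers of $I$, and such a field $u$ is a section of ${\mathcal N}$ along $S$ exactly when $\alpha(u)\in I^\nu$. We use
$$
\omega(u,u')=u\,\alpha(u')-u'\alpha(u)-\alpha([u,u']).\leqno{(2.4.1)}
$$
For a section $u$ of ${\mathcal N}$ both $\alpha(u)$ and $\alpha(Ju)=u\rho$ lie in $I^\nu$, so $\omega(u,Ju)\in I^{\nu-1}$. This function is nonnegative and $\nu-1$ is odd. Hence it lies in $I^\nu$. For two sections $u,u'$ the Cauchy-Schwarz inequality now gives $\omega(u,u')\in I^\nu$, and (2.4.1) gives $\alpha([u,u'])\in I^\nu$. This proves the claim.

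\medbreak Finally, $TW_c\cap TS=TS_c$. Indeed, if $u,u'\in TS_c$ and $u+Ju'\in TS$, then $Ju'$ is a null vector of the first kind, because $W_c\subset Z$; so $Ju'\in TS_c$. It follows that $TS+TW_c$ has dimension $l+2k$, and $\iota$ is an immersion at points of $S$. Take for $\tilde S$ the image of a small product of balls, extend $c$ to $\hat c$, and shrink $U$. Q.E.D.

\sect{3}{Conformal Martingales in Zero-Set}

\no{3.1}{Facts from Stochastic Calculus.} A {\it conformal martingale} is a bounded continuous $\C^n$-valued process $X_t$ such that all $X^j$ and $X^jX^k$ are martingales. We use the following standard facts [Revuz-Yor1999, Chapters IV--VI]. Put $\Lambda=\sum\langle X^j,\bar X^j\rangle$ and $d\langle X^j,\bar X^k\rangle=a^{jk}d\Lambda$, so that the matrix $a_t$ is positive semidefinite. For real smooth $f$, the quadratic variation and the drift of $f(X)$ are
$$
2\int\sum f_j\overline{f_k}\,a^{jk}d\Lambda\quad\hbox{and}\quad\int\sum f_{j\bar k}\,a^{jk}d\Lambda.\leqno{(3.1.1)}
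$$
Almost surely, $f(X)$ is constant on a time interval if and only if both integrands vanish $d\Lambda$-almost everywhere on it. By the occupation times formula, the first integrand vanishes almost everywhere on $\{t:f(X_t)=0\}$.

\medbreak For holomorphic $f$, the process $f(X)$ is a time-changed planar Brownian motion, so it never reaches $0$ from a nonzero value. Applying this from rational times to countably many local defining functions, we obtain the following.

\medbreak\noindent(3.1.2) Let $V$ be a closed complex subvariety of an open set $U$. Almost surely, whenever $X([s,t])\subset U$ and $X_t\in V$, we have $X([s,t])\subset V$.

\no{3.2}{Theorem (Martingales Stay in Subvarieties).} Let $X_t$, $0\leq t\leq T$, be a conformal martingale with values in a compact subset of $Z$. Then almost every path is isotropic. In particular it lies in the leaf of $X_0$.

\medbreak\noindent{\it Proof.} Fix a rational time $s$ and condition on $X_s$. By (2.3) the leaf of $X_s$ is covered by countably many isotropic subvarieties, and (3.1.2) applies to each. So almost surely $X([s,t])$ is isotropic for every $t>s$ with $X_t\sim X_s$. The events involved here and below are Borel by the last sentence of (2.1). Letting $s$ vary and using continuity, we get:

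\medbreak\noindent(3.2.1) Almost surely, if the path stays in one leaf during an interval, then it is isotropic, and stays in that leaf, on the closure of the interval.

\medbreak Call a point of $Z$ {\it good} if it has a neighborhood $U$ such that the theorem holds for all martingales with values in a compact subset of $Z\cap U$. Let ${\mathcal B}$ be the closed set of the remaining points of $Z$. Start $X$ at rational times and stop it on leaving small rational balls. This shows that almost surely the leaf of $X_t$ is locally constant in $t$ where $X_t\notin{\mathcal B}$. By (3.2.1) the path then stays in one leaf on the closure of every interval during which it avoids ${\mathcal B}$. So it suffices to prove that ${\mathcal B}$ is empty.

\medbreak Suppose not, and take $U,S,\hat c,W_c$ from (2.4). Let $X$ have values in a compact subset of $Z\cap U$. We show that almost every path stays in one leaf. By (3.2.1) this makes the points of ${\mathcal B}\cap U$ good, a contradiction. We need only consider a path which meets ${\mathcal B}$, between its first and last visits $t_1\leq t_2$.

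\medbreak The map $\hat c$ takes only countably many values on the intersection of $S$ with a leaf. Indeed, an isotropic subvariety meets $S$ in countably many connected real-analytic submanifolds. Their tangent vectors are null, so $\hat c$ is constant on each.

\medbreak Let $s$ be rational, and consider the event that $X_s\notin{\mathcal B}$ and the path next meets ${\mathcal B}$ at a time $b\leq T$. Then $X_b\in S$ and $X_b\sim X_s$. Given $X_s$, the point $X_b$ therefore lies in one of countably many fibers $W_c$. By (3.1.2) that fiber contains $X([s,b])$. Thus on each component of $\{t\in[t_1,t_2]:X_t\notin{\mathcal B}\}$ the path stays in one fiber. In particular $X([t_1,t_2])\subset\tilde S$, and for each coordinate $f$ of $\hat c$ both integrands in (3.1.1) vanish almost everywhere on these components.

\medbreak At the remaining times $X_t\in S$. Apply (3.1) to local defining functions of $S$, and to the drift of $\rho(X)\equiv0$. For almost all these times the range of $a_t$ lies in $TS\cap JTS$ and in the kernel of $\Lv\rho$. So it consists of null vectors and is tangent to the complex manifold $W_c$, on which $\hat c$ is constant. Both integrands again vanish. Hence $\hat c(X)$ is constant on $[t_1,t_2]$, and $X([t_1,t_2])$ lies in a single $W_c$, which lies in one leaf. Q.E.D.

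\sect{4}{Weights and Random Walks}

\no{4.1}{Weights.} A {\it weight} on a bounded open set $G\subset\C^n$ is a bounded plurisubharmonic function $g$ such that $g-|z|^2$ is subharmonic on every complex affine $q$-plane. Put
$$
D(G)=\inf\{\sup g-\inf g:g\hbox{ is a weight on }G\},\qquad D(\emptyset)=0.
$$
This increases with $G$ and is at most $(\diam G)^2$. Let $\Psi$ be an injective holomorphic map from an open set $O\subset\B$ to $\C^n$, and let $\sigma_1\geq\cdots\geq\sigma_n$ be the singular values of $d\Psi$. The complex Hessian of $|\Psi^{-1}|^2$ has eigenvalues $\sigma_k^{-2}$. Therefore
$$
D(\Psi(O))\leq q\sup\nolimits_O\sigma_q^2.\leqno{(4.1.1)}
$$

\no{4.2}{Lemma.} If $D(\Sigma_\delta\cap U)=O(\delta^{2\varepsilon})$ for a neighborhood $U$ of $P$, then the estimate of order $\varepsilon$ for $(0,q)$-forms holds at $P$.

\medbreak\noindent{\it Proof.} Near $\partial\Omega$ pseudoconvexity gives
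$$
\Lv r(\xi,\xi)\geq-C\left(|r||\xi|^2+|\partial r(\xi)||\xi|\right).\leqno{(4.2.1)}
$$
So $e^{r/\delta}+C_1|z|^2$ is plurisubharmonic on $U\cap\{r<\delta\}$, with $C_1$ independent of $\delta$. Take a weight $g$ on $\Sigma_\delta\cap U$ with $0\leq c\delta^{-2\varepsilon}g\leq1$, and form
$$
\max\left(c\delta^{-2\varepsilon}g+10e^{r/\delta},\,5\right)+10C_1|z|^2.
$$
The maximum equals $5$ near $r=-\delta$, so the function extends plurisubharmonically to $U\cap\{r<\delta\}$. The first entry is the larger one on $\Sigma_{\delta/2}$. Smooth by convolution, divide by a constant, and apply (S) with $\delta/4$ in place of $\delta$. Q.E.D.

\bigbreak Weights can be patched by the method of [Richberg1968].

\no{4.3}{Lemma.} Let $U_i$ be a family of open sets which is locally finite on $G$. Let $\zeta_i$ be holomorphic maps defined near $\bar U_i$, with $|\zeta_i|<1$ on $U_i$ and $|\zeta_i|=1$ on $\partial U_i$, such that the sets $\{z\in U_i:|\zeta_i|<\frac12\}$ cover $G$. Let $\epsilon_i>D(G\cap U_i)$ be bounded numbers with $\epsilon_i\leq L\epsilon_j$ whenever $U_i$ meets $U_j$. Let $\psi$ be a bounded function on $G$ such that $\psi-\epsilon_i|\zeta_i|^2$ is plurisubharmonic on $G\cap U_i$. Then $G$ has a weight $g$ with
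$$
0\leq g(z)-2L\psi(z)\leq3L\max\{\epsilon_i:z\in U_i\}.
$$

\noindent{\it Proof.} Take weights $0\leq g_i\leq\epsilon_i$ on $G\cap U_i$, and put
$$
g(z)=2L\psi(z)+\max_{U_i\ni z}\left(g_i+2L\epsilon_i(1-|\zeta_i|^2)\right).
$$
Near a point of $G\cap\partial U_i$ the $i$-th entry is less than $\frac32\epsilon_i$, while another entry is at least $\frac32\epsilon_i$. So $g$ is locally the maximum of finitely many weights. Q.E.D.

\no{4.4}{Walks.} A {\it step} in $G$ from $z$ consists in choosing a closed ball in $G$, with center $z$ and radius $t\geq0$, inside a complex affine line or $q$-plane, and running Brownian motion in that ball until it reaches the boundary sphere. The speed is normalized so that the mean duration is $t^2$. A {\it walk} $Y$ starts at a fixed point, makes a fixed finite number of steps, each chosen as a Borel function of the current position, and then rests. It is a conformal martingale. Let $A_t$ be the time spent in $q$-dimensional steps up to time $t$.

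\medbreak If $g$ is a weight, then $g(Y)-A$ is a submartingale as long as $Y$ stays in the domain of $g$. This gives:

\medbreak\noindent(4.4.1) From any stopping time until the next exit from an open set $O$, the conditional expectation of the increase of $A$ is at most $D(G\cap O)$.

\medbreak The converse is a variant of the duality in [Bu-Schachermayer1992, Poletsky1993].

\no{4.5}{Lemma.} $D(G)$ is the supremum of $\E A_\infty$ over all walks in $G$.

\medbreak\noindent{\it Proof.} Put $v_0=0$. Let $v_{k+1}(z)$ be the supremum, over all steps from $z$, of the mean of $v_k$ on the sphere, increased by $t^2$ if the step is $q$-dimensional. The functions $v_k$ are lower semicontinuous and increase with $k$. By the Lindel\"of property countably many directions and radii suffice in each supremum. Nearly optimal steps can therefore be chosen in a Borel way, and $v_k(z)$ is the supremum of $\E A_\infty$ over walks of $k$ steps from $z$. Thus $v=\lim v_k\leq D(G)$ by (4.4.1).

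\medbreak In the limit the recursion gives the sub-mean-value inequality for $-v$ on lines and for $-v-|z|^2$ on $q$-planes. So $-v$ is a weight, and $D(G)\leq\sup v$. Q.E.D.

\sect{5}{Extremal Charts and Sharp Order of Subellipticity}

\no{5.1}{Proposition.} Let $0<\kappa<1$ and $\theta>0$. There is a constant $C$ such that, for all small $\delta$ and all $a$ near $P$,
$$
D\left(\Sigma_\delta\cap B(a,\delta^\kappa)\right)\leq C\delta^{-\theta}\,d_q\left(\Sigma_{C\delta}\cap B(a,\delta^\kappa)\right)^2.
$$
The proof is given in (5.2)--(5.7). We may assume that $\theta<1/n$ and that the set on the left is nonempty.

\no{5.2}{Extremal Charts.} Let $r_a$ be the Taylor polynomial of $r$ at $a$, of a fixed degree $K$ so large that $r-r_a$ has $C^2$ norm at most $\delta$ on $B(a,\delta^\kappa)$. A {\it chart} is an injective holomorphic map $\Psi:\B\to B(a,\delta^\kappa)$ with bounded derivative. Put
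$$
\begin{aligned}
D(\Psi)&=D(\Sigma_\delta\cap\Psi(\B)),& M(\Psi)&=\delta+\sup_{z,w\in\B}\big|r_a(\Psi(z),\overline{\Psi(w)})\big|,\\
J_k(\Psi)&=\sup_\B\|\wedge^kd\Psi\|,& N(\Psi)&=M(\Psi)J_{q-1}(\Psi)J_q(\Psi).
\end{aligned}
$$
Here $\|\wedge^kd\Psi\|=\sigma_1\cdots\sigma_k$ and $J_0=1$. By (4.1.1), $J_k\geq(D(\Psi)/q)^{k/2}$ for $k\leq q$. Since $D(\Psi)\leq1$, it follows that
$$
D(\Psi)/N(\Psi)^\theta\leq C\delta^{-\theta}D(\Psi)^{1-n\theta}.\leqno{(5.2.1)}
$$
Call $\Psi$ {\it extremal} if the left side is at least half its supremum over all charts. For an extremal $\Psi$, and any injective holomorphic $\phi:\B\to\B$ with bounded derivative,
$$
\frac{D(\Psi\circ\phi)}{D(\Psi)}\leq2\left(\frac{N(\Psi\circ\phi)}{N(\Psi)}\right)^\theta.\leqno{(5.2.2)}
$$
We shall prove that for some $C\geq2$ all extremal charts satisfy
$$
D(\Psi)\leq Cd^2,\qquad\hbox{where }d=d_q\left(\Sigma_{C\delta}\cap B(a,\delta^\kappa)\right).\leqno{(5.2.3)}
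$$
This suffices. The affine chart onto $B(a,\delta^\kappa)$ has $N\leq C$, so (5.2.1) bounds its $D$ by $C\delta^{-\theta}d^{2-2n\theta}$. Since $d\geq c\delta$, we get (5.1) with $(2n+1)\theta$ in place of the arbitrary number $\theta$.

\medbreak Suppose (5.2.3) fails. Then there are $\delta_j\to0$, points $a_j$, and extremal charts $\Psi_j$ with
$$
D_j:=D(\Psi_j)>j\,d_q\left(\Sigma_{j\delta_j}\cap B(a_j,\delta_j^\kappa)\right)^2.\leqno{(5.2.4)}
$$
Write $M_j=M(\Psi_j)$. After passing to a subsequence, $\delta_j/M_j$ converges. By Montel's theorem we may also assume that, locally uniformly,
$$
\rho_j=\frac{r_{a_j}\circ\Psi_j}{M_j}\to\rho,\qquad\frac{\wedge^kd\Psi_j}{J_k(\Psi_j)}\to\Xi_k\quad(k=q-1,q),
$$
where the first convergence holds for the polarizations on $\B\times\B$. At this stage $\rho$ or $\Xi_k$ might vanish identically.

\no{5.3}{Step One: Keeping the Walk Inside the Chart.} Let $v=(1-|z|^2)^{\theta/2}$, and let $\phi_b$ be an automorphism of $\B$ with $\phi_b(0)=b$. On $\frac12\B$ the function $v\circ\phi_b$ is comparable to $v(b)$, and $\|d\phi_b\|\leq C(1-|b|^2)^{1/2}$. So (5.2.2) gives
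$$
D\left(\Sigma_{\delta_j}\cap\Psi_j\phi_b(\tfrac12\B)\right)<CD_jv(b).
$$
The complex Hessian of $-v$ is at least $cv$ times the Bergman metric of $\B$. Hence $-v\circ\phi_b-cv(b)|z|^2$ is plurisubharmonic on $\frac12\B$. Choose points $b$ so that the sets $\phi_b(\frac14\B)$ cover $\B$ and the sets $\phi_b(\frac12\B)$ are locally finite. Apply (4.3) with $\zeta_b=2(\Psi_j\phi_b)^{-1}$ and $\psi=-CD_j\,v\circ\Psi_j^{-1}$. We obtain a weight $g$ on $\Sigma_{\delta_j}\cap\Psi_j(\B)$ with $|g\circ\Psi_j|\leq CD_jv$.

\medbreak By (4.5) this set carries a walk $Y$ with $\E A_\infty\geq D_j/2$. Let $\tau$ be the first time at which $|\Psi_j^{-1}(Y)|\geq t_0$, where $t_0<1$. Since $g(Y)-A$ is a submartingale and $v(\Psi_j^{-1}(Y))$ is a supermartingale,
$$
\E(A_\infty-A_\tau)\leq2CD_j(1-t_0^2)^{\theta/2}.
$$
Fix $t_0$, independent of $j$, so that this is at most $D_j/4$. Put
$$
X^{(j)}_t=\Psi_j^{-1}(Y_{t\wedge\tau}),\qquad A^{(j)}_t=A_{t\wedge\tau}/D_j.
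$$
Then $\frac14\leq\E A^{(j)}_\infty\leq1$. In particular $\tau>0$, and $X^{(j)}$ is a conformal martingale in $\{|z|\leq t_0\}$.

\no{5.4}{Step Two: Passing to the Limit.} By (4.4.1),
$$
\E\big(A^{(j)}_\infty\big)^2=2\,\E\int\big(A^{(j)}_\infty-A^{(j)}_t\big)\,dA^{(j)}_t\leq2.
$$
Use $A^{(j)}+\Lambda^{(j)}$ as the new time, with $\Lambda^{(j)}$ as in (3.1), and keep both processes constant after this clock stops. Its final value has expectation at most $2$. In the new time the Markov and Cauchy-Schwarz inequalities give $\E(A^{(j)}_\infty-A^{(j)}_T)\leq2T^{-1/2}$. So $\E A^{(j)}_T\geq\frac18$ for $T=256$.

\medbreak Both $A^{(j)}$ and $\Lambda^{(j)}$ are now $1$-Lipschitz. By the Burkholder-Davis-Gundy inequality and Kolmogorov's criterion, the laws of $(X^{(j)},A^{(j)})$ on $[0,T]$ are tight. Let $(X,A)$ be the limit in law of a subsequence. Then $X$ is a conformal martingale in $\{|z|\leq t_0\}$ with a fixed starting point, $A$ is continuous and nondecreasing, $A_0=0$, and
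$$
\E A_T\geq\tfrac18.\leqno{(5.4.1)}
$$
For open $O\subset\B$ and $s<t$, the product of $A_t-A_s$ with the indicator of $\{X([s,t])\subset O\}$ is a lower semicontinuous function of the path. So (4.4.1) gives
$$
\E\big(A_t-A_s\,;\,X([s,t])\subset O\big)\leq\liminf_{j\to\infty}\frac{D(\Sigma_{\delta_j}\cap\Psi_j(O))}{D_j}.\leqno{(5.4.2)}
$$

\no{5.5}{Step Three: Subvarieties on Which No Time Is Spent.} Let $V$ be a subvariety of $\B$, possibly all of $\B$. Suppose that either

\smallbreak\noindent(i) $\delta_j/M_j\to0$ and $\rho(z,\bar w)=0$ for all $z,w\in V$, or

\smallbreak\noindent(ii) one of $\Xi_{q-1},\Xi_q$ vanishes on $V$.

\smallbreak\noindent We claim that almost surely $dA$ gives no mass to $\{t:X_t\in V\}$.

\medbreak Stratify $V$ by its iterated singular loci. By (3.1.2) the times spent in a stratum form an interval. The stratum is covered by countably many relatively open pieces $W=\Phi(\B\cap\{z''=0\})$, where $z=(z',z'')$ and $\Phi$ embeds a neighborhood of $\bar\B$ holomorphically in $\B$. Since $A$ is continuous, it suffices to show for fixed $s<t$ that $A_t=A_s$ almost surely on the event $X([s,t])\subset W$.

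\medbreak For $0<\epsilon<1$ put $\phi_\epsilon(z)=\Phi(z',\epsilon z'')$. Its image contains $W$, and its derivative is bounded independently of $\epsilon$. We have
$$
\limsup_{j\to\infty}N(\Psi_j\circ\phi_\epsilon)/N(\Psi_j)=O(\epsilon).
$$
The gain comes from the factor $M$ in case (i) and from a factor $J_k$ in case (ii). Apply (5.2.2) and (5.4.2) with $O=\phi_\epsilon(\B)$, and let $\epsilon\to0$. This proves the claim.

\no{5.6}{Step Four: The Chart Lies Close to the Boundary.} Suppose $\delta_j/M_j\to0$. Pulling back (4.2.1) gives
$$
\Lv\rho_j(\xi,\xi)\geq-C\left(|d\Psi_j\xi|^2+|\partial\rho_j(\xi)||d\Psi_j\xi|\right).
$$
The images of the charts have diameter tending to $0$, so $d\Psi_j\to0$ locally uniformly. Hence $\rho$ is plurisubharmonic. Moreover $|\rho_j(X^{(j)})|\leq2\delta_j/M_j$, so $\rho(X)\equiv0$.

\medbreak By (3.2) and (2.3), $X$ stays in a fixed countable union of isotropic subvarieties. Then (5.5)(i) gives $A_T=0$, contrary to (5.4.1). We conclude that $M_j\leq C\delta_j$, and so $\Psi_j(\B)\subset\Sigma_{C\delta_j}$.

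\no{5.7}{Step Five: The Chart Contains a Large Disk.} By (5.4.1) and (5.5)(ii) there is a ball $O\Subset\B$, on whose closure $\Xi_{q-1}$ and $\Xi_q$ have no zeros, such that the left side of (5.4.2) is positive for some $s<t$. On $O$ the singular value $\sigma_q$ of $d\Psi_j$ is comparable to $\ell_j=J_q(\Psi_j)/J_{q-1}(\Psi_j)$. So (5.4.2) and (4.1.1) give $D_j\leq C\ell_j^2$ for large $j$.

\medbreak Let $x$ be the center of $O$. Choose unitary coordinates in source and target in which $d\Psi_j(x)$ is diagonal with decreasing positive entries. Let $h=(h',h'')$ be the restriction of $\Psi_j$ to $x+\C^q$, where $h'$ consists of the first $q$ components. All $q\times q$ minors of $dh$ are bounded by $J_q(\Psi_j)$. At $x$ we have $|\det dh'|\geq cJ_q(\Psi_j)$, and the other minors vanish. By Cauchy's estimates and Cramer's rule,
$$
\|(dh')^{-1}\|\leq C/\ell_j,\qquad\|dh''(dh')^{-1}\|\leq1
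$$
on a ball around $x$ of radius independent of $j$. Continuation along rays defines a branch of $(h')^{-1}$ on the ball of radius $c\ell_j$ around $h'(x)$. After a translation of its domain, $h\circ(h')^{-1}$ is a $q$-disk of radius $c\ell_j\geq c'D_j^{1/2}$ in $\Psi_j(\B)\subset\Sigma_{C\delta_j}$. This contradicts (5.2.4) and proves Proposition (5.1). Q.E.D.

\no{5.8}{Proof of Theorem (1.3).} Let $\eta>\eta_q$, and let $U$ be a small neighborhood of $P$. By (5.1) with $\kappa=\theta$, we have $D(\Sigma_\delta\cap B(a,\delta^\theta))<\epsilon:=C\delta^{2/\eta-\theta}$ for all $a\in U$. Apply (4.3) to finitely many of these balls, with $\psi=\epsilon\delta^{-2\theta}|z|^2$. We get $D(\Sigma_\delta\cap U)\leq C\delta^{2/\eta-3\theta}$. Since $\theta$ is arbitrary, (4.2) gives $s_q\geq1/\eta$. The opposite inequality $s_q\leq1/\eta_q$ follows from (N). Q.E.D.

\sect{6}{Multiplicity and Size of Disks}

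\bigbreak We take $P=0$. The unitary family of ideals below is from [D'Angelo1982]. It is used in [Edigarian2026] to bound the size of holomorphic disks near a point of finite type. We need such a bound with the exact exponent, together with an improvement where the Levi form is more degenerate.

\no{6.1}{D'Angelo's Ideals.} We first recall why $\mu\leq(m/2)^{n-1}$. Let $I$ be a proper ideal as in (1.4). The holomorphic part $h$ of a Taylor polynomial of $r$ of high degree lies in $I$. Let $\gamma(t)$ be a curve germ in the smooth hypersurface $\{h=0\}$. The lowest homogeneous part of $r\circ\gamma$ has degree $e\leq m\,\ord\gamma$. It has no harmonic terms and is subharmonic by (4.2.1), so it contains the monomial $|t|^e$. Hence $\ord\gamma^*I\leq e/2\leq\frac m2\ord\gamma$. By [D'Angelo1982, Theorem 2.7], an ideal in $k$ variables whose order along every curve $\gamma$ is at most $\ell\,\ord\gamma$ has codimension at most $\ell^k$. Apply this on $\{h=0\}$.

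\medbreak Now let $\mu<\infty$ and fix $K\geq2\mu$. Let ${\mathcal P}$ be the space of holomorphic polynomials of degree $\leq K$ vanishing at $0$, and let $N=\dim{\mathcal P}$. A real polynomial $R$ of degree $\leq K$ can be written
$$
R=R(0)+2\re h+\sum_{1\leq|\alpha|\leq K}a_\alpha\bar z^\alpha=R(0)+2\re h+|F|^2-|G|^2,
$$
where $h,a_\alpha\in{\mathcal P}$, $F_\alpha=\frac12(a_\alpha+z^\alpha)$, and $G_\alpha=\frac12(a_\alpha-z^\alpha)$. We say that the maps $f=(h,F-{\mathsf U}G)\in{\mathcal P}^{N+1}$, with ${\mathsf U}$ a unitary matrix, are {\it associated} to $R$.

\medbreak Let $f$ be associated to the Taylor polynomial $r_0$ of degree $K$, and let ${\mathfrak m}$ be the maximal ideal. Then $(f)+{\mathfrak m}^{\mu+1}$ is an ideal as in (1.4). Its codimension is at most $\mu$, so by Nakayama's lemma $(f)$ has codimension at most $\mu$. Conversely, modulo any ideal $I$ as in (1.4) we have $h=0$ and $|F|^2=|G|^2$, so $I$ contains an associated $f$. Thus $2\mu$ is twice the largest codimension of these ideals $(f)$, which is D'Angelo's invariant.

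\no{6.2}{Lemma.} There is a constant $C$ with the following property. Let $R$ be a real polynomial of degree $\leq K$ sufficiently close to $r_0$. Let $Q$ be a sufficiently small connected set containing $0$, with $|R(z,\bar w)|\leq M\leq1$ for all $z,w\in Q$. Then:

\smallbreak\noindent(i) $\diam Q\leq CM^{1/(2\mu)}$.

\smallbreak\noindent(ii) If there is a holomorphic map $\beta:\Delta\to Q$ with $\beta(0)=0$, $|\beta'(0)|=s>0$ and $\beta_i'(0)=0$, then
$$
(\diam z_i(Q))^\mu\leq CM^{1/2}\left(M^{1/2}/s+M^{1/(2\mu)}\right).
$$

\noindent{\it Proof.} By maximizing an interpolation determinant, choose $N$ points of $\bar Q$, with repetitions allowed, such that every element of ${\mathcal P}$ is bounded on $Q$ by $N$ times its largest absolute value at these points. Let ${\mathbf F},{\mathbf G}$ be the square matrices whose columns are the values of $F,G$ at these points. The hypothesis gives $|h|\leq2M$ on $Q$ and ${\mathbf F}^*{\mathbf F}-{\mathbf G}^*{\mathbf G}=O(M)$. The positive square roots of ${\mathbf F}^*{\mathbf F}$ and ${\mathbf G}^*{\mathbf G}$ then differ by $O(M^{1/2})$. Polar decomposition gives a unitary ${\mathsf U}$ with ${\mathbf F}-{\mathsf U}{\mathbf G}=O(M^{1/2})$. So some $f$ associated to $R$ satisfies $|f|\leq CM^{1/2}$ on $Q$.

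\medbreak Since the unitary group is compact, we may assume that $f$ lies in a small neighborhood of a fixed $f_0$ associated to $r_0$. Let $e$ be a column of $\mu$ polynomials which span ${\mathcal O}_{\C^n,0}/(f_0)$, with $e_1=1$. Apply the preparation theorem to the finite map germ $(z,f)\mapsto(f(z),f)$ at $(0,f_0)$. It gives a holomorphic matrix ${\mathbf A}(y,f)$ with
$$
z_i\,e(z)={\mathbf A}(f(z),f)\,e(z).\leqno{(6.2.1)}
$$
Put $\chi(t,y,f)=\det(t-{\mathbf A}(y,f))$. Then $\chi(z_i,f(z),f)=0$. So the monic polynomial $\chi(\cdot,0,f)$ of degree $\mu$ is $O(M^{1/2})$ on $z_i(Q)$. A connected set on which such a polynomial is bounded by $\epsilon$ has diameter at most $2\mu\epsilon^{1/\mu}$. This proves (i).

\medbreak For (ii) we may assume that $M^{1/2}/s$ is small, since otherwise (i) suffices. Let $v=\beta'(0)/s$. Cauchy's estimate gives $|df(0)v|\leq CM^{1/2}/s$. Changing $f$ by a linear map of this size, we get $\tilde f$ with $d\tilde f(0)v=0$. By (6.2.1) and its derivative along $v$, the matrix ${\mathbf A}(0,\tilde f)$ kills both $e(0)$ and $de(0)v$. The second vector is nonzero, because $(e,f_0)$, and hence $(e,\tilde f)$, is an immersion at $0$. The two vectors are independent because $e_1=1$. So the matrix has corank at least $2$, and $\partial_y\chi(0,0,\tilde f)=0$. Therefore
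$$
|\partial_y\chi(t,y,f)|\leq C\left(|t|+|y|+M^{1/2}/s\right).
$$
By (i), this improves the bound for $\chi(\cdot,0,f)$ on $z_i(Q)$ by the required factor. Q.E.D.

\no{6.3}{Lemma.} Fix $\kappa,\theta,C_0>0$ and $K$ with $\kappa K\geq1$. If $\Gamma:\B^k\to\Sigma_{C_0\delta}\cap B(a,C_0\delta^\kappa)$ is holomorphic, then the polarization of $r_a\circ\Gamma$ is $O(\delta)$ on $\delta^\theta\B^k\times\delta^\theta\B^k$.

\medbreak\noindent{\it Proof.} The polarization is bounded on $\B^k\times\B^k$. On the smaller set it therefore differs by $O(\delta)$ from a polynomial of degree at most $1/\theta$. This polynomial is $O(\delta)$ on the diagonal. Rescale to the unit ball and use the equivalence of norms on polynomials of bounded degree. Q.E.D.

\no{6.4}{Proof of Theorem (1.5)(b).} Put $\kappa=1/(4\mu')$ and fix $K\geq4\mu'$. Consider a $q$-disk in $\Sigma_\delta$ with center $a$ near $0$ and radius $t\leq\delta^\kappa$. In any fixed neighborhood of $H$ there is an $(n-q+1)$-plane $H'$ transversal to the tangent plane of the disk at $a$. By compactness of the Grassmannian the transversality can be made uniform. The implicit function theorem then gives a holomorphic map $\Gamma$ of $\Delta$ into the intersection of the disk with $a+H'$, with $\Gamma(0)=a$ and $|\Gamma'(0)|\geq ct$.

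\medbreak The restriction of $r_a$ to $a+H'$ is close to that of $r_0$ to $H$. So (6.3) and (6.2)(i), in dimension $n-q+1$, give $t\delta^\theta\leq C\delta^{1/(2\mu')}$ for every $\theta>0$. For small $\delta$ this also excludes disks of radius greater than $\delta^\kappa$, by restriction. Hence $\eta_q\leq2\mu'$. Now apply Theorem (1.3), and (6.1) to $\Omega\cap H$. Q.E.D.

\bigbreak For the rest of the note $q=1$, $\kappa=\frac1{50\mu}$, and $K=100\mu$. The {\it Levi eigenvalues} at $p$ are the eigenvalues of $\Lv r$ on the kernel of $\partial r(p)$.

\no{6.5}{Lemma.} Let $p\in\Sigma_\delta$ be near $0$, and suppose that two Levi eigenvalues at $p$ are at most $\delta^\kappa$. Then, for every fixed $C_0$,
$$
d_1\left(\Sigma_{C_0\delta}\cap B(p,\delta^\kappa)\right)\leq C\delta^{\frac1{2\mu}+\frac\kappa{4\mu}}.
$$

\noindent{\it Proof.} Write $\lambda=\delta^\kappa$ and $\theta=\kappa/(8\mu+4)$. Let $\gamma_0$ be a $1$-disk of radius $t$ in this set, with center $a$. Put $\gamma(\zeta)=\gamma_0(t\delta^\theta\zeta/4)$. By (6.3) and Cauchy's estimates, $r\circ\gamma=O(\delta)$ in the $C^2$ norm on $2\Delta$. Choose $i$ with $|\gamma_i'(0)|\geq ct\delta^\theta$. By the hypothesis there is a unit vector $v$ with $v_i=0$ such that, at $a$, we have $\partial r(v)=0$ and $\Lv r(v,v)=O(\lambda)$. We thicken $\gamma$ in the direction $v$.

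\medbreak Fix a constant vector $e$ with $\partial r(e)\neq0$ near $0$. Along $\gamma$ put $\alpha=\partial r(v)/\partial r(e)$ and $\tilde v=v-\alpha e$. Then $\alpha(0)=0$ and $\alpha=O(\lambda)$. Differentiating $\partial r(\tilde v)=0$ gives
$$
\partial r(e)\,\alpha_{\bar\zeta}=\Lv r(\tilde v,\gamma').
$$
By (4.2.1) the Hermitian form $\Lv r(\xi,\xi)+\delta^{-1}|\partial r(\xi)|^2+C\delta|\xi|^2$ is nonnegative along $\gamma$. It is $O(\delta)$ on $\gamma'$ and $O(\lambda)$ on $\tilde v$. The Cauchy-Schwarz inequality gives $\alpha_{\bar\zeta}=O(\sqrt{\delta\lambda})$. By the Cauchy transform there is a holomorphic function $\alpha_0$ on $\Delta$ with $\alpha_0(0)=0$ and $\alpha-\alpha_0=O(\sqrt{\delta\lambda})$.

\medbreak Let $s=\sqrt{\delta/\lambda}\leq\lambda$. Choose the constant $b$ so that $2b\,\partial r(e)+\sum r_{kl}v_kv_l=0$ at $a$, and put
$$
\Gamma(\zeta_1,\zeta_2)=\gamma(\zeta_1)+s\zeta_2\big(v-\alpha_0(\zeta_1)e\big)+bs^2\zeta_2^2\,e.
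$$
Taylor's formula at $\gamma(\zeta_1)$ gives, on $\B^2$,
$$
r\circ\Gamma=r\circ\gamma+O\left(s\sqrt{\delta\lambda}+s^2\lambda+s^3\right)=O(\delta).
$$
Apply (6.3) to $\Gamma$. Then apply (6.2)(ii), in coordinates centered at $a$, to $Q=\Gamma(\delta^\theta\B^2)$ and $\beta(\zeta)=\Gamma(0,\delta^\theta\zeta)$. We obtain $(t\delta^{2\theta})^\mu\leq C\delta^{\frac12+\frac\kappa2-\theta}$, which is the assertion. Q.E.D.

\sect{7}{Subelliptic Estimate of Order Conjectured by D'Angelo}

\bigbreak We now prove Theorem (1.5)(a). Where two Levi eigenvalues are small, the gain in (6.5) absorbs the loss in (5.1). Elsewhere we use an explicit chart, modeled on the coordinates of [Catlin1989, Cho1994], in which there is no loss.

\no{7.1}{Reduction to Exit Probabilities.} Let $U$ be a small ball around $0$. By (4.2) it suffices to prove that $D:=D(\Sigma_\delta\cap U)$ is $O(\delta^{1/\mu})$. Suppose instead that $D^\mu/\delta\to\infty$ along a sequence $\delta\to0$. Choose numbers $M$ with
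$$
M/\delta\to\infty,\qquad M\leq\delta\log(1/\delta),\qquad M=o(D^\mu).
$$
Take a walk $Y$ in $\Sigma_\delta\cap U$ with $\E A_\infty\geq D/2$, and let $p$ be its starting point. For an open set $O\ni p$, let $\pi(O)$ be the probability that $Y$ leaves $O$. By (4.4.1),
$$
D/2\leq D(\Sigma_\delta\cap O)+\pi(O)D.
$$
We reach a contradiction by finding, along a subsequence, sets $O$ with
$$
D(\Sigma_\delta\cap O)=O(M^{1/\mu})\quad\hbox{and}\quad\pi(O)\to0.\leqno{(7.1.1)}
$$

\no{7.2}{Case of Two Small Levi Eigenvalues.} Suppose two Levi eigenvalues at $p$ are at most $\delta^\kappa$. Take $O=B(p,\delta^\kappa)$. By (6.5), and (5.1) with $\theta=\kappa/(2\mu)$, we have $D(\Sigma_\delta\cap O)\leq C\delta^{1/\mu}$. Since $q=1$, the process $|Y-p|^2-A$ is a martingale. So $\pi(O)\leq\delta^{-2\kappa}D(\Sigma_\delta\cap O)\to0$, and (7.1.1) holds.

\no{7.3}{Case of at Most One Small Levi Eigenvalue.} Take unitary coordinates centered at $p$ in which the kernel of $\partial r(p)$ is $\{z_n=0\}$ and the Levi form is diagonal, with eigenvalues $\lambda_k>\delta^\kappa$ for $2\leq k\leq n-1$. Put $R=r_p-r(p)$. Introduce the holomorphic functions
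$$
z_1,\qquad u_k=\lambda_k^{-1/2}R_{\bar k}(z,0)\quad(2\leq k\leq n-1),\qquad w=R(z,0).
$$
Without the factors $\lambda_k^{-1/2}$ they form a polynomial map with bounded coefficients, whose differential at $0$ has an inverse of norm $O(\delta^{-\kappa})$. So $(z_1,u,w)$ are coordinates, ranging over a polydisk of radius $\varrho=c\delta^{2\kappa}$, on a subset of $B(p,\delta^\kappa)$. In these coordinates the Taylor coefficients of $R$ of degree $d$ are $O(\varrho^{-d})$.

\medbreak When the antiholomorphic variables are set to $0$, we have $R=w$ and $\partial R/\partial\bar u_k=u_k$. Hence
$$
R=2\re w+|u|^2+\varphi(z_1)+2\re\sum b_k(z_1)\bar u_k+{\mathcal E},
$$
where $\varphi$ and $b_k$ are power series in $z_1,\bar z_1$ divisible by $|z_1|^2$. Each monomial of ${\mathcal E}$ either has degree $\geq2$ and contains $w$ or $\bar w$, or has degree $\geq3$ and is at least quadratic in $u,\bar u$.

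\medbreak Let $t_0=\delta^{1/(4\mu)}$. On the polydisk $|z_1|\leq t_0$, $|u_k|\leq M^{1/2}$, $|w|\leq M$, the absolute values of the terms of ${\mathcal E}$ sum to $O(Mt_0\varrho^{-3})=o(M)$. Those of the terms of $\varphi$ and $b_k$ of degree greater than $10\mu$ sum to $o(\delta)$. Let $t\leq t_0$ be the largest number such that the absolute values of all coefficients of degree $\leq10\mu$ in $\varphi(tz_1)/M$ and $b_k(tz_1)/M^{1/2}$ have sum at most $1$. Let $\Psi$ send $(z_1,u,w)\in\B$ to the point with coordinates $(tz_1,M^{1/2}u,Mw)$, and take $O=\Psi(\B)$.

\medbreak The polarization of $R$ is $O(M)$ on $O\times O$. By (6.2)(i), $\diam O\leq CM^{1/(2\mu)}$, which gives the first half of (7.1.1). It also gives $t<t_0$ for small $\delta$, so the sum of coefficients equals $1$. Along a subsequence, $R\circ\Psi/M$ therefore converges to a polynomial
$$
\rho=2\re w+|u|^2+\varphi^*(z_1)+2\re\sum b_k^*(z_1)\bar u_k,
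$$
where $\varphi^*$ and the $b_k^*$ are divisible by $|z_1|^2$ and are not all zero. As in (5.6), $\rho$ is plurisubharmonic on $\B$.

\medbreak The leaf of $0$ in $\{\rho=0\}$ is a single point. To see this, let $\gamma=(z_1,u,w)$ be a disk in $\{\rho=0\}$ with $\gamma(0)=0$. By isotropy $w=\rho(\gamma,0)=0$. Since $\gamma'$ lies in the kernel of $\Lv\rho$, the function $\rho_{\bar u_k}\circ\gamma=u_k+b_k^*(z_1)$ is antiholomorphic. Comparing holomorphic and mixed terms gives $u_k=0$ and $b_k^*(z_1)=0$. Then $\varphi^*(z_1)=0$ as well. So $z_1$ is not an open map, and $\gamma$ is constant.

\medbreak Stop $\Psi^{-1}(Y)$ when its norm reaches $\frac12$, and use its $\Lambda$ as the new time, as in (5.4). The final value of this clock exceeds $T$ with probability at most $1/T$. On $[0,T]$ the laws are tight. Because $\delta/M\to0$, every limit is a conformal martingale in $\{\rho=0\}$ starting at $0$. By (3.2) it is constant. Hence $\limsup\pi(O)\leq1/T$ for every $T$. This proves the second half of (7.1.1), and with it Theorem (1.5)(a). Q.E.D.

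\bigbreak\noindent{\sc References}

\medbreak\noindent[Bu-Schachermayer1992] Shangquan Bu and Walter Schachermayer, Approximation of Jensen measures by image measures under holomorphic functions and applications. {\it Trans. Amer. Math. Soc.} \textbf{331} (1992), 585--608.

\medbreak\noindent[Catlin1983] David Catlin, Necessary conditions for subellipticity of the $\bar\partial$-Neumann problem. {\it Ann. of Math.} \textbf{117} (1983), 147--171.

\medbreak\noindent[Catlin1987] David Catlin, Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains. {\it Ann. of Math.} \textbf{126} (1987), 131--191.

\medbreak\noindent[Catlin1989] David Catlin, Estimates of invariant metrics on pseudoconvex domains of dimension two. {\it Math. Z.} \textbf{200} (1989), 429--466.

\medbreak\noindent[Catlin-Cho2008] David Catlin and Jae-Seong Cho, Sharp estimates for the $\bar\partial$-Neumann problem on regular coordinate domains. arXiv:0811.0830.

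\medbreak\noindent[Catlin-D'Angelo2010] David Catlin and John P. D'Angelo, Subelliptic estimates. In: {\it Complex Analysis}, Trends in Mathematics, Birkh\"auser, 2010, pp.75--94. arXiv:0906.0009.

\medbreak\noindent[Cho1994] Sanghyun Cho, Boundary behavior of the Bergman kernel function on some pseudoconvex domains in $\C^n$. {\it Trans. Amer. Math. Soc.} \textbf{345} (1994), 803--817.

\medbreak\noindent[Dall'Ara-Mongodi2023] Gian Maria Dall'Ara and Samuele Mongodi, Sharp subelliptic estimates in the $\bar\partial$-Neumann problem via an uncertainty principle. arXiv:2310.18246.

\medbreak\noindent[D'Angelo1982] John P. D'Angelo, Real hypersurfaces, orders of contact, and applications. {\it Ann. of Math.} \textbf{115} (1982), 615--637.

\medbreak\noindent[D'Angelo1993] John P. D'Angelo, {\it Several Complex Variables and the Geometry of Real Hypersurfaces}. CRC Press, 1993.

\medbreak\noindent[Diederich-Fornaess1978] Klas Diederich and John Erik Fornaess, Pseudoconvex domains with real-analytic boundary. {\it Ann. of Math.} \textbf{107} (1978), 371--384.

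\medbreak\noindent[Edigarian2026] Armen Edigarian, Kobayashi completeness of pseudoconvex domains: finite type and a smooth counterexample. arXiv:2610.28833.

\medbreak\noindent[Khanh-Zampieri2008] Tran Vu Khanh and Giuseppe Zampieri, Precise subelliptic estimates for a class of special domains. arXiv:0812.2560.

\medbreak\noindent[Kim-Zaitsev2021] Sung-Yeon Kim and Dmitri Zaitsev, Triangular resolutions and effectiveness for holomorphic subelliptic multipliers. {\it Adv. Math.} \textbf{387} (2021). arXiv:2003.06482.

\medbreak\noindent[Kohn1979] Joseph J. Kohn, Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions. {\it Acta Math.} \textbf{142} (1979), 79--122.

\medbreak\noindent[Poletsky1993] Evgeny A. Poletsky, Holomorphic currents. {\it Indiana Univ. Math. J.} \textbf{42} (1993), 85--144.

\medbreak\noindent[Revuz-Yor1999] Daniel Revuz and Marc Yor, {\it Continuous Martingales and Brownian Motion}, 3rd ed. Springer, 1999.

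\medbreak\noindent[Richberg1968] Rolf Richberg, Stetige streng pseudokonvexe Funktionen. {\it Math. Ann.} \textbf{175} (1968), 257--286.

\medbreak\noindent[Siu2010] Yum-Tong Siu, Effective termination of Kohn's algorithm for subelliptic multipliers. {\it Pure Appl. Math. Q.} \textbf{6} (2010), 1169--1241.

\medbreak\noindent[Siu2017] Yum-Tong Siu, New procedure to generate multipliers in complex Neumann problem and effective Kohn algorithm. arXiv:1703.06257.

\medbreak\noindent[Siu2023] Yum-Tong Siu, Effective Kohn algorithm for special domain defined by functions depending on all variables. arXiv:2306.16494.

\end{document}
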